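\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tA}{\mathrm{A}}
\newcommand{\tB}{\mathrm{B}}
\newcommand{\tD}{\mathrm{D}}
\newcommand{\tE}{\mathrm{E}}
\newcommand{\tF}{\mathrm{F}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Actions of Chevalley groups on spheres\\ and Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The least $n$ for which the simply connected Chevalley group over $\Z$ of type $\tB_r$ ($r\geq3$), $\tD_r$ ($r\geq4$), $\tE_6$, $\tE_7$ or $\tE_8$ acts non-trivially by homeomorphisms on $\R^n$, or on $S^{n-1}$, is $2r+1$, $2r$, $27$, $56$ or $128$ respectively. The lower bounds hold for all mod $2$ acyclic manifolds and homology spheres. This answers a question of Bridson, Grunewald and Vogtmann for these groups. For $\tE_8$ the minimum is smaller than the dimension of any non-trivial linear representation.
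\end{abstract}

\section{Introduction}

This paper concerns actions by homeomorphisms of the group $\Gamma(\Phi)=G(\Z)$, where $G$ is the simply connected Chevalley group with root system $\Phi$. A representation of $G$ of dimension $n$ makes $\Gamma(\Phi)$ act on $\R^n$ and on $S^{n-1}$. So does a symmetric space of dimension $n$, together with its sphere at infinity. For the orthogonal groups and the groups of type $\tE$, we show that nothing smaller is possible. Define $d(\Phi)$ and $v(\Phi)$ by the following table.
\[
\begin{array}{c|ccccc}
\Phi & \tB_r\ (r\geq3) & \tD_r\ (r\geq4) & \tE_6 & \tE_7 & \tE_8\\ \hline
d(\Phi) & 2r+1 & 2r & 27 & 56 & 128\\
v(\Phi) & 2r-1 & 2r-2 & 16 & 27 & 57
\end{array}
\]

\begin{theorem}\label{main}
Let $\Phi$ be a root system in the table. If $n<d(\Phi)$, then every action of $\Gamma(\Phi)$ on a mod $2$ acyclic $n$-manifold, or on a mod $2$ homology $(n-1)$-sphere, is trivial. If $n=d(\Phi)$, there are non-trivial actions on $\R^n$ and on $S^{n-1}$.
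\end{theorem}

The theorem addresses the following question of Bridson, Grunewald and Vogtmann (see \cite{BGV}).\smallskip

\noindent\textbf{Question}. \textit{Let $G$ be an affine group scheme over $\Z$ and let $R$ be a ring of $S$-integers in a number field. What is the least dimension of a sphere, or a Euclidean space, on which $G(R)$ acts non-trivially? Can there be actions below the first dimension in which $G(R)$ has a non-trivial real representation?}\smallskip

\begin{corollary}\label{rings}
\emph{(a)} Theorem \ref{main} holds for $G(R)$ whenever $R$ is a ring of $S$-integers in a number field with a real embedding.

\emph{(b)} The group $\Gamma(\tE_8)$ acts non-trivially on $\R^{128}$ and $S^{127}$, but it has no non-trivial real representation of dimension less than $248$.
\end{corollary}

The actions in (b) are the classical ones on the symmetric space and its boundary. What is new is that they have the least possible dimension.

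For $SL(n,\Z)$ the problem was studied by Parwani \cite{Parwani}, and by Zimmermann \cite{Zimmermann} in the smooth case. Bridson and Vogtmann, who point out a gap in \cite{Parwani}, solved it in \cite{BV}.

\begin{theorem}[Bridson--Vogtmann]
If $n\geq3$ and $k<n$, then $SL(n,\Z)$ acts trivially on every mod $2$ acyclic $k$-manifold and every mod $2$ homology $(k-1)$-sphere.
\end{theorem}

The analogous sharp result for $Sp(2n,\Z)$, $n\geq 3$, with mod $3$ homology, is due to Bridson, Grunewald and Vogtmann, and independently to Zimmermann (see \cite{BGV}). For other groups, \cite{BGV} gives lower bounds in terms of the ranks of elementary abelian subgroups, and Ye \cite{YeLow} obtains the lower bound $r$ in type $\tD_r$. The groups of types $\tA_1$, $\tB_2$ and $\mathrm{G}_2$ map onto $\Z_2$, and so act on the line. After Theorem \ref{main}, the only type left over $\Z$ is $\tF_4$. There we fall short by one dimension: the answer is $25$ or $26$ (Theorem \ref{F4}).

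Our results also bear on the topological form of Zimmer's conjecture (see \cite{Weinberger, YeSurvey}). The number $v(\Phi)$ is the least dimension of a real flag manifold of $G$. The conjecture predicts that an action of a lattice of $G(\R)$ on a compact manifold of smaller dimension has finite image. Brown, Fisher and Hurtado \cite{BFH} proved this for smooth actions. Theorem \ref{main} gives it for continuous actions of $\Gamma(\Phi)$ on homology spheres. We also treat the following class of manifolds, which is close to one considered by Ye \cite{YeEuler} for $SL(n,\Z)$.

\begin{theorem}\label{euler}
Let $\Phi$ be a root system in the table, and let $M$ be a closed connected manifold with odd Euler characteristic. If $\dim M<v(\Phi)$, then every action of $\Gamma(\Phi)$ on $M$ has finite image.
\end{theorem}

All of our arguments use torsion, and they do not apply to torsion-free lattices. The basic technique is that of \cite{Parwani} and \cite{BV}. The centralizer of an involution acts on its fixed set, where induction applies, and a torsion element that acts trivially forces the kernel to be large. To reach dimensions far above the rank, we use Borel's formula and count orbits of characters. For $\tE_8$ the orbits of the Weyl group give only $120$. The last eight dimensions come from a quadratic bound for the adjoint group of type $\tD_8$, applied to the fixed set of an involution.

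Section 2 contains the group theory. In section 3 we recall the necessary Smith theory, prove Theorem \ref{main} and its corollary, and treat $\tF_4$. Theorem \ref{euler} is proved in section 4.

\subsection*{Definitions and Notation}

All actions are by homeomorphisms, and $X^H$ is the fixed set of $H$. We write $\Z_k$ for $\Z/k\Z$. A \textit{generalized manifold} is a separable metrizable cohomology manifold over $\Z_2$ (see \cite{Borel, Sheaf}). Topological manifolds without boundary are examples. A \textit{mod $2$ acyclic $n$-manifold} is a generalized $n$-manifold with the compactly supported $\Z_2$-cohomology of $\R^n$. A \textit{mod $2$ homology $(n-1)$-sphere} is a compact generalized $(n-1)$-manifold with the $\Z_2$-cohomology of $S^{n-1}$; it is empty when $n=0$. We call a space of either kind a \textit{space of size $n$}.

Our references for Chevalley groups and root systems are \cite{Steinberg} and \cite{Bourbaki}. Let $Q$, $P$ and $Q^\vee$ be the root, weight and coroot lattices of $\Phi$, and let $W$ be the Weyl group. In a simply laced system all roots count as long. The group $\Gamma=\Gamma(\Phi)$ is generated by the root elements $x_\alpha(1)$. For $\lambda\in Q^\vee$ let $h(\lambda)$ be the value of the cocharacter $\lambda$ at $-1$. These elements form a group
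\[
T\cong Q^\vee/2Q^\vee .
\]
Its character group is $P/2P$, where $\mu\in P$ sends $h(\lambda)$ to $(-1)^{\langle\mu,\lambda\rangle}$. The character defined by a root is called a \textit{root class}. The center $Z$ of $\Gamma$ is the common kernel of the root classes. The element $w_\alpha=x_\alpha(1)x_{-\alpha}(-1)x_\alpha(1)$ has square $h(\alpha^\vee)$, and the $w_\alpha$ generate a finite group $N$ with $N/T=W$. A closed subsystem $\Psi\subset\Phi$ gives a homomorphism $\Gamma(\Psi)\to\Gamma(\Phi)$ that sends root elements to root elements.

\section{Normal subgroups and finite subgroups}

From now on $\Phi$ is either in the table or equal to $\tF_4$. The elements $x_\alpha(s)$ and $x_\beta(t)$ commute if $\alpha+\beta$ is neither a root nor zero. If $\alpha,\beta$ are long and $\gamma,\delta$ are short, then
\begin{align}
[x_\alpha(s),x_\beta(t)]&=x_{\alpha+\beta}(\pm st) &&\text{if }\alpha+\beta\in\Phi,\label{c1}\\
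[x_\alpha(s),x_\gamma(t)]&=x_{\alpha+\gamma}(\pm st)\,x_{\alpha+2\gamma}(\pm st^2) &&\text{if }\alpha+\gamma\in\Phi,\label{c2}\\
[x_\gamma(s),x_\delta(t)]&=x_{\gamma+\delta}(\pm 2st) &&\text{if $\gamma+\delta$ is a long root.}\label{c3}
\end{align}
Each long root is a sum of two long roots, and each short root is the sum of a long root and a short root. Hence $\Gamma$ is perfect, and it is normally generated by $x_\alpha(1)$ for any long root $\alpha$.

The next lemma is a variant of an argument in \cite{BGV}.

\begin{lemma}\label{normal}
If $g\in\Gamma$ is non-central and has finite order, then its normal closure contains the kernel of $\Gamma\to G(\Z_{2^k})$ for some $k$.
\end{lemma}

\begin{proof}
By the normal subgroup theorem \cite{Margulis}, a non-central normal subgroup of $\Gamma$ has finite index. By the congruence subgroup property \cite{Matsumoto}, it contains the kernel of the surjection
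\[
\Gamma\to G(\Z_m)=\prod_p G(\Z_{p^{k_p}})
\]
for some $m=\prod p^{k_p}$. It suffices to show that the image of the normal closure of $g$ contains each factor $H=G(\Z_{p^{k_p}})$ with $p$ odd.

This image contains the normal subgroup $[g,H]$ of $H$. The integer matrix $\operatorname{Ad}(g)$ is non-trivial and has finite order, so it is non-trivial modulo $p$ by Minkowski's lemma. Thus $g$ is non-central in $G(\Z_p)$. The latter group is perfect, and simple modulo its center, so $[g,H]$ maps onto it. The kernel of $H\to G(\Z_p)$ is a $p$-group. Hence $H/[g,H]$ is a perfect $p$-group, and is trivial.
\end{proof}

We need the orbits of $W$ on the characters of $T$. In types $\tB_r$ and $\tD_r$ we use the standard orthonormal basis $\varepsilon_1,\dots,\varepsilon_r$, and we put $z=h(2\varepsilon_1)$. This is a central involution. A \textit{spin character} is a character of $T$ that is non-trivial on $z$.

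\begin{lemma}\label{orbits}
\begin{enumerate}
\item[(a)] In types $\tB_r$ and $\tD_r$ there are $2^{r-1}$ spin characters. The sign changes in $W$ permute them transitively, except in type $\tD_r$ with $r$ even, where there are two orbits of size $2^{r-2}$.
\item[(b)] In type $\tD_4$ we have $Z\cong(\Z_2)^2$, and triality permutes its involutions cyclically. The four extensions to $T$ of a non-trivial character of $Z$ form a $W$-orbit. The group $\Gamma(\tF_4)$ has the same subgroup $T$, and these twelve characters form one orbit of $W(\tF_4)$.
\item[(c)] In type $\tE_6$ the orbits of non-trivial characters have sizes $27$ and $36$. In type $\tE_8$ they have sizes $120$ and $135$, and the first consists of the root classes.
\item[(d)] In type $\tE_7$ the non-trivial classes in $Q/2P$ are the $63$ root classes, which form one orbit. The other classes form orbits of sizes $28$ and $36$. There is an element $\theta\in N$, lying over $-1\in W$, such that each of these $64$ characters is non-trivial on $\theta^2$.
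\end{enumerate}
\end{lemma}

\begin{proof}
(a) The spin characters are represented by the vectors $\frac12(\pm1,\dots,\pm1)$. Two such vectors are congruent modulo $2P$ exactly when they are equal or opposite. The group $W$ contains all sign changes in type $\tB_r$, and the even ones in type $\tD_r$.

(b) The first assertions follow from (a) and triality. The systems $\tF_4$, $\tB_4$ and $\tD_4$ have the same coroot lattice, and the twelve characters are the classes of the short roots of $\tF_4$.

(c) Here $P/2P\cong Q/2Q$, and $W$ induces the full orthogonal group of the non-degenerate form $\frac12(x,x)$ modulo $2$ \cite[Ch.~VI, \S4, Exercises]{Bourbaki}. By Witt's theorem the orbits of non-zero vectors are the non-singular vectors, which are the root classes, and the singular ones.

(d) The alternating form on $Q/2Q$ has a radical of order two, and $W$ induces $Sp(6,\Z_2)$ on the quotient (same reference). This group is transitive on the $63$ non-trivial characters of the quotient. The other $64$ characters, when added to $\frac12(x,x)$, give the quadratic refinements of the symplectic form. They fall into orbits of sizes $28$ and $36$ according to the Arf invariant.

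Choose seven mutually orthogonal roots $\beta_i$, and let $\theta$ be the product of the commuting elements $w_{\beta_i}$. It lies over $-1$, and $\theta^2=h(\sum\beta_i)$. For $\mu\in P$ we have
\[
\sum(\mu,\beta_i)\equiv\sum(\mu,\beta_i)^2=2(\mu,\mu)\pmod 2 .
\]
If $\mu\notin Q$, then $(\mu,\mu)\in\frac32+2\Z$, so this number is odd.
\end{proof}

We now describe some finite subgroups in the orthogonal types. Let $L$ be the lattice with basis $e_1,f_1,\dots,e_r,f_r$ and quadratic form $q(\sum s_ie_i+t_if_i)=\sum s_it_i$. In type $\tB_r$ we add one more basis vector $u_0$, orthogonal to the others, with $q(u_0)=1$. Then $\Gamma$ is the integral spin group of $L$ (see \cite[Appendix C]{Conrad}). The kernel of $\Gamma\to SO(L)$ is $\langle z\rangle$, and we denote the image by $\Omega$.

Write $\sigma_a$ for the reflection in a vector $a\in L$ with $q(a)=\pm1$. If $q(a)=q(a')=\pm1$, the Clifford product $aa'$ belongs to $\Gamma$ and maps to $\sigma_a\sigma_{a'}$. So $\Omega$ contains all such products of two reflections.

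\begin{lemma}\label{twosided}
In type $\tD_r$ there is a decomposition $L\otimes\R=\R^r\oplus\R^r$ such that $\Omega$ contains
\[
(E_+\rtimes\Alt_r)\times(E_-\rtimes\Alt_r).
\]
Here each factor acts on its own summand, $E_\pm$ is the group of even sign changes, and $\Alt_r$ is the group of even permutations of the coordinates.
\end{lemma}

\begin{proof}
Consider the lattice $\{(x,y)\in P\times P: x-y\in Q\}$ with the form $\frac12(|x|^2-|y|^2)$. This form is integer valued. The lattice contains $Q\times Q$, of determinant $\pm16$, with index $4$, so it is unimodular. An indefinite even unimodular lattice is determined by its signature \cite[Ch.~V]{Serre}, so we may identify this lattice with $L$. For each root $\alpha$, the vectors $(\alpha,0)$ and $(0,\alpha)$ have $q=1$ and $q=-1$ respectively. Even sign changes and even permutations are products of an even number of root reflections.
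\end{proof}

In type $\tB_r$, put $u_i=e_i+f_i$ and $v_i=e_i-f_i$ for $1\leq i\leq r$. The vectors $u_0,\dots,u_r,v_1,\dots,v_r$ are mutually orthogonal, with $q(u_i)=1$ and $q(v_i)=-1$. The elements
\[
a_{ij}=\sigma_{u_i}\sigma_{u_j}\quad(0\leq i<j\leq r),\qquad b_{ij}=\sigma_{v_i}\sigma_{v_j}\quad(1\leq i<j\leq r)
\]
generate a subgroup $\Delta\cong(\Z_2)^{2r-1}$ of $\Omega$. Its preimage $\widetilde\Delta$ in $\Gamma$ is the subgroup of $N$ that lies over the sign changes. The next lemma starts our induction.

\begin{lemma}\label{B3}
Let $\Phi=\tB_3$.
\begin{enumerate}
\item[(a)] The element $\tau=u_0u_1u_2u_3$ is a central involution of $\widetilde\Delta$, and $\tau\notin T$.
\item[(b)] Each of $a_{12}$ and $b_{12}$ lies in the first factor of a subgroup $\Alt_4\times\Alt_4$ of $\Omega$.
\item[(c)] Let $\Omega'\subset\Omega$ be the image of the spin group $\Gamma(\tB_2)$ of the sublattice $\langle u_0,e_1,f_1,e_2,f_2\rangle$. The normal closure of $a_{12}$ in $\Omega'$ contains $b_{12}$.
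\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the Clifford algebra $\tau^2=1$, and $\tau$ anticommutes with each $u_i$ and commutes with each $v_i$. Its image in $\Omega$ negates $u_0$, while $T$ fixes $u_0$.

(b) The vectors $u_1$, $u_3-e_1-e_2$, $u_2$ have $q=1$ and form a basis of a root system $\tA_3$. The vectors $v_1-e_3$, $v_3$, $v_2-e_3$ are orthogonal to them, and form a basis of a root system $\tA_3$ for the form $-q$. The even parts of the two Weyl groups generate $\Alt_4\times\Alt_4$, and the first factor contains $a_{12}$. For $b_{12}$, replace each $f_i$ by $-f_i$ in these vectors.

(c) The element $u_1u_2$ lies over $-1\in W(\tB_2)$. So in the quotient of $\Gamma(\tB_2)$ by its normal closure we have $x_{-\alpha}(1)=x_\alpha(1)^{\pm1}$ for every root $\alpha$. We compute in this quotient. If $\alpha$ is long and $\gamma$ is short, one of $\alpha\pm\gamma$ is not a root, so $x_\alpha(1)$ commutes with $x_\gamma(1)$. By \eqref{c2}, every short root element now equals a long root element, so the short root elements commute with each other. By \eqref{c3}, $x_\alpha(2)=1$ for all long $\alpha$, and hence $w_\alpha^2=1$. For $\alpha=\varepsilon_1-\varepsilon_2$, the image of $w_\alpha^2$ in $\Omega$ is $a_{12}b_{12}$.
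\end{proof}

\section{Actions on spheres and acyclic manifolds}

In this section $X$ is a space of size $n$. We use two classical theorems. For the first, see \cite{Borel}, \cite{Sheaf}, or the account in \cite[\S4]{BV}. The second is \cite[Ch.~XIII, Theorem 2.3]{Borel}, applied in the acyclic case to the one-point compactification.

\begin{theorem}[Smith]\label{smith}
If a finite $2$-group $H$ acts on $X$, then $X^H$ is a space of some size $n(H)\leq n$. Equality holds only if $H$ acts trivially.
\end{theorem}

\begin{theorem}[Borel]\label{borel}
If an elementary abelian $2$-group $E$ acts on $X$, then
\[
n-n(E)=\sum_{[E:H]=2}\bigl(n(H)-n(E)\bigr).
\]
\end{theorem}

\begin{definition}
The \textit{weights} of $E$ on $X$ are the $n$ terms of the list in which the trivial character occurs $n(E)$ times and each non-trivial character $\chi$ occurs $n(\ker\chi)-n(E)$ times. For $t\in E$, let $\supp(t)$ be the set of positions in this list whose character is non-trivial on $t$.
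\end{definition}

Apply Theorem \ref{borel} to $X^A$, where $A$ is a subgroup of $E$. We find that the weights of $E$ on $X^A$ are those weights on $X$ that are trivial on $A$, and that $n(A)$ is their number. In particular $|\supp(t)|=n-n(t)$, which we call the \textit{codimension} of $t$. So $t$ acts trivially if and only if $\supp(t)$ is empty, and $t$ acts trivially on $X^s$ if and only if $\supp(t)\subset\supp(s)$. The map $\supp$ is a homomorphism, the operation on sets being symmetric difference. If a larger group acts on $X$, the normalizer of $E$ preserves the multiplicities of the weights.

The parity of the codimension is governed by orientation, as in the work of Smith and Bredon (see \cite{Orientation}). Our fixed sets need not be cohomology manifolds over $\Z$, so we give a proof with $\Z_4$ coefficients.

\begin{lemma}\label{parity}
If a group $H$ acts on $X$, there is a homomorphism $\epsilon:H\to\{\pm1\}$ such that $\epsilon(t)=(-1)^{n-n(t)}$ for every involution $t\in H$. In particular, $t$ has even codimension if $t$ is a square or if $H$ is perfect.
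\end{lemma}

\begin{proof}
Let $Y=X$ in the acyclic case, and let $Y$ be the open cone on $X$ otherwise. Then $H_c^*(Y;\Z_2)$ is a copy of $\Z_2$ in degree $n$. The sequence $0\to\Z_2\to\Z_4\to\Z_2\to0$ shows that $H_c^*(Y;\Z_4)$ is a copy of $\Z_4$ in degree $n$, which maps onto $H_c^n(Y;\Z_2)$. Let $\epsilon$ be the action of $H$ on this copy of $\Z_4$.

Put $C=\langle t\rangle$. Since $C$ acts freely off $Y^t$, restriction to $Y^t$ is an isomorphism on compactly supported equivariant cohomology in high degrees. The spectral sequences for $Y$ and $Y^t$ have one row each. For large $i$ we obtain isomorphisms
\[
H^{i-n}\bigl(C;H_c^n(Y;\Lambda)\bigr)\cong H^{i-n(t)}(C;\Lambda),\qquad \Lambda=\Z_4,\ \Z_2,
\]
compatible with reduction modulo $2$. If $t$ acts on $\Z_4$ by a sign $\eta$ and $j>0$, the reduction $H^j(C;\Z_4)\to H^j(C;\Z_2)$ is non-zero exactly when $\eta=(-1)^j$. Choose $i$ with $i-n(t)$ even. Reduction is then non-zero on the right, and so $\epsilon(t)=(-1)^{i-n}=(-1)^{n-n(t)}$.
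\end{proof}

We next dispose of finite quotients. Put
\[
b(\Phi)=\begin{cases}
7 & \text{for }\tB_3,\\
28 & \text{for }\tB_4,\ \tD_4,\ \tF_4,\\
\max(155,\,2^{r-1}-1) & \text{for }\tB_r,\ \tD_r\text{ with }r\geq5,\\
155 & \text{for }\tE_6,\ \tE_7,\ \tE_8.
\end{cases}
\]
Then $b(\Phi)\geq d(\Phi)$ throughout the table, and $b(\tD_r)\geq r^2$.

\begin{lemma}\label{faithful}
If $\Gamma$ acts non-trivially on $X$ and $n<b(\Phi)$, then every non-central element of finite order acts non-trivially.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{normal} there is a least $k\geq0$ such that $x_\alpha(2^k)$ acts trivially for the long roots $\alpha$. Since $x_\alpha(1)$ normally generates $\Gamma$, we have $k\geq1$.

Consider a subsystem of long roots of type $\tA_l$ or $\tD_l$. Let $U$ be the abelian group generated by the $x_\alpha(1)$, where $\alpha=\varepsilon_i-\varepsilon_{l+1}$ in the first case and $\alpha=\varepsilon_i+\varepsilon_j$ in the second. It is normalized by $SL(l,\Z)$, and $2^{k-1}U/2^kU$ is isomorphic to $(\Z_2)^l$ or to its exterior square. This elementary abelian group acts non-trivially on $X$. So its weights include an $SL(l,\Z_2)$-orbit of non-trivial characters.

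For $\tA_l$ such an orbit has $2^l-1$ elements. For $\tD_l$ it consists of the alternating forms of a given rank. It has $35$ or $28$ elements if $l=4$, and $155$ or $868$ elements if $l=5$. Use $\tA_3$ for $\tB_3$, use $\tD_4$ in rank four, and use $\tD_5$ or $\tA_{r-1}$ in higher rank. In each case $n\geq b(\Phi)$, a contradiction.
\end{proof}

\begin{theorem}\label{Dr}
Suppose that $\Gamma(\tD_r)$ acts non-trivially on $X$, where $r\geq4$ and $n<b(\tD_r)$.
\begin{enumerate}
\item[(a)] If $z$ acts trivially, then $n-n(E_+\times E_-)\geq2r$.
\item[(b)] If $r$ is even and the whole center acts trivially, then $n\geq r^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
In both cases $\Omega$ acts. By Lemma \ref{faithful}, each of $E_+$ and $E_-$ acts effectively. A character of $E_\pm$ is a subset $S$ of $\{1,\dots,r\}$, taken up to complement. Call $S$ \textit{large} if its $\Alt_r$-orbit has at least $r$ elements. Every non-trivial character is large, except for the two-element subsets when $r=4$. So the characters that are not large lie in a proper subgroup.

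It follows that $E_+\times E_-$ has a weight $(S,S')$ with $S$ large, and a weight with $S'$ large. If these lie in different orbits of $\Alt_r\times\Alt_r$, there are at least $2r$ non-trivial weights. If they lie in one orbit, it has at least $r^2$ elements. This proves (a).

For (b), let $\theta_\pm\in E_\pm$ change all $r$ signs. Some weight $(S,S')$ is non-trivial on $\theta_+$, which means that $|S|$ is odd. The product $\theta_+\theta_-=-I$ comes from the center, so it acts trivially, and $|S'|$ is odd too. Both sets are large, so the orbit of this weight has at least $r^2$ elements.
\end{proof}

The bound in (b) is attained by the symmetric space of $SO(r,r)$.

\begin{proof}[Proof of Theorem \ref{main}]
In types $\tB_r$, $\tD_r$, $\tE_6$ and $\tE_7$, the group $G$ has a real representation of dimension $d(\Phi)$. It acts on this vector space and on its sphere of rays. The symmetric space of the split group $\tE_8$ is a Hadamard manifold of dimension $248-120=128$. It is homeomorphic to $\R^{128}$, and its visual boundary is $S^{127}$. The group $\Gamma$ acts non-trivially on all of these spaces.

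Now suppose that $\Gamma$ acts non-trivially on a space $X$ of size $n<d(\Phi)$. Lemma \ref{faithful} applies, and we derive a contradiction in each type.
\smallskip

CASE 1: $\Phi=\tD_r$.

If $r\geq5$, each orbit of spin characters has more than $2r$ elements by Lemma \ref{orbits}(a). So no weight of $T$ is a spin character, and $z$ acts trivially. If $r=4$, then $n\leq7$, and at most one of the three orbits in Lemma \ref{orbits}(b) occurs among the weights. So some central involution acts trivially. After composing the action with a triality automorphism we may assume that it is $z$. Theorem \ref{Dr}(a) now gives $n\geq2r$.
\smallskip

CASE 2: $\Phi=\tB_r$.

We have $n\leq2r$. We first show that $z$ acts trivially. Otherwise all $2^{r-1}$ spin characters are weights of $T$. So $r\leq4$, and each of them occurs once.

If $r=4$, choose a central involution $z'\neq z$ of $\Gamma(\tD_4)$. Exactly four of the eight weights are trivial on $z'$. So $\Gamma(\tD_4)$ acts non-trivially on the space $X^{z'}$ of size $4$, contrary to Case 1.

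If $r=3$, the three remaining non-trivial characters form one orbit, and there is no room for them among the weights. Hence $T$ acts trivially on $X^z$. By Lemma \ref{faithful}, so does $\Gamma$. The group $T\times\langle\tau\rangle\cong(\Z_2)^4$ therefore has fixed set $X^z$, and has exactly four non-trivial weights. It acts effectively, so by Lemma \ref{parity} the map $\supp$ embeds it in the group of even subsets of a four-element set. That group has order $8$, a contradiction.

Thus $\Omega$ acts, and $\Delta\cong(\Z_2)^{2r-1}$ acts effectively. By Lemma \ref{parity}, $\supp$ embeds $\Delta$ in the group of even subsets of an $n$-element set. So $n=2r$, and $\supp$ is an isomorphism onto this group. In particular the weights of $\Delta$ are distinct, and they form a set $\Sigma$ with $2r$ elements. We proceed by induction on $r$.

Let $r=3$. Take a subgroup $\Alt_4\times\Alt_4$ from Lemma \ref{B3}(b). Its orbits on the non-trivial characters of its subgroup $(\Z_2)^2\times(\Z_2)^2$ have sizes $3$, $3$ and $9$. Each factor $(\Z_2)^2$ acts non-trivially and $n=6$, so the weights are the two orbits of size $3$, each taken once. Hence $a_{12}$ and $b_{12}$ have codimension $2$.

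Let $\rho\in\Omega$ permute the three pairs $(e_i,f_i)$ cyclically. It normalizes $\Delta$, and so acts on $\Sigma$. The supports of $a_{12}$, $a_{23}$, $a_{13}$ are the sides of a triangle $\Sigma_+\subset\Sigma$, and $\rho$ rotates this triangle. In the same way the $b_{ij}$ give a triangle $\Sigma_-$. These are different orbits of $\rho$, because $\supp$ is injective. So $\Sigma$ is their disjoint union. The image $\bar\tau\in\Delta$ of $\tau$ commutes with $\rho$. Its support is a non-empty union of orbits and has even size, so it is $\Sigma$.

Put $g=\bar\tau b_{12}=-\sigma_{v_3}$. Then $\supp(g)=\Sigma\setminus\supp(b_{12})$ contains $\supp(a_{12})$. So $a_{12}$ acts trivially on $X^g$, while $b_{12}$ does not. But $\Omega'$ commutes with $g$ and hence acts on $X^g$. This contradicts Lemma \ref{B3}(c).

Let $r\geq4$. For $1\leq i\leq r$, put $g_i=-\sigma_{v_i}$ if $r$ is odd, and $g_i=-\sigma_{u_i}$ if $r$ is even. Then $g_i\in\Delta$, and $n(g_i)\leq2r-2$. The spin group of the orthogonal complement of $\langle e_i,f_i\rangle$ is $\Gamma(\tB_{r-1})$. Its image commutes with $g_i$, and by induction it acts trivially on $X^{g_i}$. This image contains a subgroup of $\Delta$ of rank $2r-3$, and it does not contain $g_i$. So $\Delta$ has a subgroup of rank $2r-2$ whose elements have supports inside $\supp(g_i)$. Hence $|\supp(g_i)|\geq2r-1$, and by parity $\supp(g_i)=\Sigma$. This holds for every $i$, which contradicts the injectivity of $\supp$.
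\smallskip

CASE 3: $\Phi=\tE_6$ or $\tE_7$.

The group $T$ acts non-trivially, so it has a non-trivial weight $\chi$. For $\tE_6$, Lemma \ref{orbits}(c) gives $n\geq27$. For $\tE_7$ we have $n<63$, so $\chi$ lies in the orbit of size $28$ or the orbit of size $36$. The element $\theta$ of Lemma \ref{orbits}(d) centralizes $T$, so it acts on $X^{\ker\chi}$. The codimension of $\theta^2$ in this space is the multiplicity of $\chi$. It is even by Lemma \ref{parity}, and so $n\geq56$.
\smallskip

CASE 4: $\Phi=\tE_8$.

Since $n\leq127$, Lemma \ref{orbits}(c) shows that the non-trivial weights of $T$ are the $120$ root classes, each taken once. So $n(T)\leq7$.

In the standard coordinates, the $112$ roots $\pm\varepsilon_i\pm\varepsilon_j$ form a subsystem $\tD_8$, and the other $128$ roots have all coordinates $\pm\frac12$. Put $z=h(2\varepsilon_1)$. The root classes trivial on $z$ are the $56$ classes from $\tD_8$. Therefore
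\[
n(z)=n(T)+56\leq63 .
\]
The center of $\Gamma(\tD_8)$ is generated by $h(2\varepsilon_1)$ and $h(\varepsilon_1+\dots+\varepsilon_8)$. The second element maps to $1$ in $\Gamma(\tE_8)$, since $\varepsilon_1+\dots+\varepsilon_8$ is twice a root. So $\Gamma(\tD_8)$ acts on $X^z$, and its center acts trivially there. The action is non-trivial, because the weight $\varepsilon_2-\varepsilon_3$ is non-trivial on $h(\varepsilon_1-\varepsilon_2)$. Theorem \ref{Dr}(b) gives $n(z)\geq64$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rings}]
(a) The group $G(R)$ is generated by root elements \cite{Matsumoto}. By \eqref{c1} and \eqref{c2}, it is normally generated by $\Gamma$. This gives the lower bound. The actions in dimension $d(\Phi)$ extend to $G(\R)$, and hence to $G(R)$.

(b) Consider a non-trivial representation of $\Gamma(\tE_8)$ of dimension less than $248$. By superrigidity \cite[Ch.~VIII]{Margulis}, it agrees on a subgroup of finite index with a rational representation of $G$. The latter is trivial in these dimensions, so the image is finite. Take the group $U\cong\Z^8$ attached, as in Lemma \ref{faithful}, to a subsystem $\tA_8$. It acts non-trivially, so a non-trivial character of $U$ of finite order occurs in the complexified representation. Some power of this character has prime order $p$, and $SL(8,\Z)$ is transitive on the $p^8-1$ characters of order $p$. So at least $255$ characters occur, which is impossible.
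\end{proof}

The group $\Gamma(\tF_4)$ acts linearly on $\R^{26}$. Our lower bound is one less.

\begin{theorem}\label{F4}
Every action of $\Gamma(\tF_4)$ on a space of size $n<25$ is trivial.
\end{theorem}

\begin{proof}
Suppose that the action is non-trivial. Let $V\subset T$ be the center of $\Gamma(\tD_4)$, and let $z\in V$ be the central involution of $\Gamma(\tB_4)$. By Lemma \ref{orbits}(b), the twelve characters that are non-trivial on $V$ have a common multiplicity $m$. Thus
\[
n=n(V)+12m,\qquad n(z)=n(V)+4m .
\]
Lemma \ref{faithful} gives $m\geq1$, so $n(V)\leq12$. By Theorem \ref{Dr}(b), $\Gamma(\tD_4)$ acts trivially on $X^V$. It acts non-trivially on $X^z$, and the fixed set of $E_+\times E_-$ in $X^z$ contains $X^V$. Theorem \ref{Dr}(a) gives $4m\geq8$. Hence $m=2$, $n(V)=0$ and $n(z)=8$. But then $\Gamma(\tB_4)$ acts non-trivially on a space of size $8$, contrary to Theorem \ref{main}.
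\end{proof}

\section{Actions on manifolds of odd Euler characteristic}

Let $M$ be a closed connected $n$-manifold with odd Euler characteristic. Then $n$ is even. By Floyd's theorem (see \cite[Ch.~III]{Borel}), passing to the fixed set of an involution preserves the parity of the Euler characteristic. So every finite $2$-group $S$ acting on $M$ fixes a point $x$.

For $H\subset S$, let $n(H)$ now denote the dimension of the component of $M^H$ through $x$. This component is a generalized manifold, and $n(H)=n$ only if $H$ acts trivially. Borel's formula holds for these numbers \cite[Ch.~XIII, Theorem 4.3]{Borel}. So an elementary abelian subgroup of $S$ again has $n$ weights, and they are permuted by its normalizer in $S$. The proof of Lemma \ref{parity} applies to a group that acts on a generalized manifold $Y$ and fixes $x$, with $H^*(Y,Y-x)$ in place of $H_c^*(Y)$.

\begin{proof}[Proof of Theorem \ref{euler}]
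Suppose that $n<v(\Phi)$ and that the image is infinite. By the normal subgroup theorem, the kernel is central.

In type $\tB_r$, take $S=\widetilde\Delta$. If $z$ acts trivially, then $\Delta$ acts effectively, and $n\geq2r-1$. Otherwise every spin character is a weight of $T$. So $2^{r-1}\leq n<2r-1$, which forces $r=3$ and $n=4$. The four weights of $T\times\langle\tau\rangle$ then form one $S$-orbit. They are non-trivial on $z$, and they agree on $\tau$ by Lemma \ref{B3}(a). So $\tau$ or $\tau z$ acts trivially, although neither is central in $\Gamma$.

In type $\tD_r$ we have $n\leq2r-4$, since $n$ is even. First let $S$ be a Sylow $2$-subgroup of $N$. Its image in $W$ contains the even sign changes. For $r=4$ it is transitive on each of the orbits of size $4$ in Lemma \ref{orbits}(b). As in Case 1, we may therefore assume that $z$ acts trivially. Now take $S=E_+\times E_-$. This group has rank $2r-2$, and the kernel of its action has order at most $2$. So $n\geq2r-3$, a contradiction.

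In types $\tE_6$ and $\tE_8$, take a subsystem $\tD_5$ or $\tD_8$ respectively, and let $S\subset N$ lie over its even sign changes. The element $z$ of this subsystem is non-central in $\Gamma$. So some weight of $T$ restricts to a spin character of the subsystem. By Lemma \ref{orbits}(a), its $S$-orbit has at least $16$ elements for $\tE_6$, and at least $64$ for $\tE_8$. Hence $n\geq v(\Phi)$.

In type $\tE_7$, take a subsystem $\tD_6+\tA_1$. Let $S\subset N$ lie over the group generated by the even sign changes of $\tD_6$ and the reflection of $\tA_1$. That group contains $-1$, so $\theta\in S$. The element $z$ of $\tD_6$ is non-trivial on exactly the $32$ root classes outside the subsystem, and $S$ permutes these transitively. Choose a weight $\chi$ of $T$ that is non-trivial on $z$. If $\chi$ is a root class, then $n\geq32$. Otherwise its multiplicity is even, as in Case 3, and its orbit has at least $16$ elements by Lemma \ref{orbits}(a). Again $n\geq32$.
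\end{proof}

Theorem \ref{euler} is sharp for $\tE_6$. Its flag manifold of dimension $16$ has $27$ Bruhat cells, and so has odd Euler characteristic.

The gap for $\tF_4$ cannot be closed by counting dimensions of fixed sets of $2$-groups. A finite $2$-subgroup normalizes a maximal torus. It acts on the two-dimensional zero weight space of the $26$-dimensional representation through a group generated by at most one reflection, so it fixes a non-zero vector. Subtracting $1$ from all the fixed-set dimensions of that representation therefore gives numbers that still satisfy Theorem \ref{borel} and Lemma \ref{parity}. We do not know whether $\Gamma(\tF_4)$ acts non-trivially on $\R^{25}$ or on $S^{24}$.

\end{document}
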